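\documentclass[parskip=half]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Ends and conformal infinities of Einstein manifolds with symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

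\begin{document}
\maketitle

\begin{abstract}
We prove that a complete Einstein manifold of negative scalar curvature with a non-zero Killing field has exactly one end of infinite volume, unless it belongs to an explicit family of local products with the hyperbolic plane. Nothing is assumed about the cohomogeneity, the curvature or the asymptotics. In particular, a Poincar\'e--Einstein manifold with a continuous symmetry has connected conformal infinity, whatever its Yamabe type. We also show that in cohomogeneity one the geometry at infinity can be prescribed: every aspherical homogeneous Riemannian manifold of dimension at least three is the conformal infinity of a complete Einstein metric.
\end{abstract}

\tableofcontents

\section{Introduction}

Cort\'es and Saha \cite{CS} have shown that, up to scale, only two complete Einstein metrics on $\R^4$ are invariant under the Heisenberg group extended by $\mathrm{SO}(2)$: the complex hyperbolic metric and the one-loop deformed universal hypermultiplet. Modulo a lattice, each of them has one end of infinite volume and one of finite volume. The same shape occurs for the quaternionic K\"ahler manifolds of \cite{CRT}, for Thompson's Einstein metrics foliated by solvsolitons \cite{T}, and for the circle-invariant four-manifolds of Li and Liu \cite{LL}. The Einstein equation alone does not force it. If $(Y,h)$ is closed with $\Ric_h=-(n-1)h$, $n=\dim Y$, then
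\begin{equation}\label{wormhole:eq}
dt^2+\cosh^2(t)\,h
\end{equation}
is Einstein with two ends of infinite volume. Such metrics are excluded by the theorems of Witten--Yau \cite{WY} and Cai--Galloway \cite{CG} when the conformal infinity has non-negative Yamabe constant, and by those of Wang \cite{Wa} and Li--Wang \cite{LW} when the bottom of the spectrum is large enough.

In this paper we show that a single Killing field suffices to exclude them, in every dimension and every cohomogeneity. We also determine the homogeneous spaces on which every invariant metric occurs as the conformal infinity of a complete solution with principal orbits only.

Let $Y=G/K$ be an aspherical homogeneous space of dimension at least three. Every invariant metric on $Y$ is the conformal infinity of a complete invariant Einstein metric on $\R\times Y$, and this property characterizes asphericity (Theorem \ref{fill:thm}). The group may be solvable, semisimple or non-unimodular, and the metric is arbitrary. The closest earlier result is that of \cite{T}, where the orbits are homothetic to a unimodular solvsoliton. If $G$ is unimodular and not semisimple, then the second end has finite volume (Proposition \ref{cusp:prop}). On the other hand, there is a complete solution with orbits $S^2\times\R^{13}$, all of them principal (Proposition \ref{ex:prop}). So the Alekseevskii conjecture, proved by B\"ohm and Lafuente \cite{BL}, does not extend to cohomogeneity one.

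The ends are studied by means of the metric $g/|X|^2$ associated with a Killing field $X$. For \emph{static} metrics, that is when $X^\perp$ is integrable, this is the optical metric of general relativity. In that case connectedness at infinity is a form of topological censorship \cite{GSWW}, and the comparison and splitting theory was developed by Brendle \cite{Br}, Wylie \cite{Wy} and Borghini--Fogagnolo \cite{BF}. We follow their idea and add two ingredients. In Riemannian signature the twist of $X$ enters the comparison with a favourable sign (Proposition \ref{riccati:prop}). Moreover, every end of infinite volume lies at finite optical distance (Proposition \ref{escape:prop}), which replaces all asymptotic hypotheses.

Our main result is that a complete Einstein manifold of negative scalar curvature with non-discrete isometry group has exactly one end of infinite volume, apart from the explicit exceptions of Definition \ref{cyl:def} (Theorem \ref{main:thm}). Unless the universal cover splits off a hyperbolic plane, that end carries the whole fundamental group (Corollary \ref{pi1:cor}). For Poincar\'e--Einstein and for quaternionic K\"ahler manifolds there are no exceptions (Corollaries \ref{PE:cor} and \ref{QK:cor}). Section \ref{ends:sec} can be read independently of Section \ref{sol:sec}.

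\section{Riemannian metrics with symmetry}

This section introduces the two classes of metrics under consideration. Throughout, $(M,g)$ is a connected Riemannian manifold of dimension $n+1\ge 3$.

\subsection{Ends and the optical metric of a Killing field}\label{optical:sec}

Suppose that $g$ is complete and that $X\not\equiv 0$ is a Killing field, with flow $\psi_\tau$. We put
\[
V=|X|,\qquad M^\circ=\{V>0\},\qquad \ell=\log V,\qquad \xi=X/V,\qquad \hat g=V^{-2}g ,
\]
and call $\hat g$ the \emph{optical metric} on $M^\circ$. Norms, gradients, Laplacians and volumes always refer to $g$.

The zero set of $X$ is a union of closed submanifolds of codimension at least two, so $M^\circ$ is connected and of full measure. In normal coordinates at a zero, $X$ is linear with a non-zero skew-symmetric matrix. Hence $1/V$ is locally integrable on $M$, and so is $|\nabla\ell|\le|\nabla X|/V$. We call a compact domain $C\subset M$ with smooth boundary \emph{admissible} if
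\begin{equation}\label{adm:eq}
\int_{\partial C\cap M^\circ}|\nabla\ell|<\infty .
\end{equation}
By the coarea formula and Sard's theorem, almost every sublevel set of a smooth exhaustion function is admissible. The complement of an admissible domain has finitely many components.

\begin{mydef}
We say that $M$ has \emph{exactly one end of infinite volume} if, for every compact $C\subset M$, precisely one component of $M\setminus C$ has infinite volume.
\end{mydef}

It is enough to check this for admissible domains, since every compact set is contained in one.

\begin{mydef}\label{cyl:def}
We call $(M,g)$ \emph{cylindrical} if $M=\R\times S$ and
\[
g=dt^2+\cosh^2(\sqrt n\,t)\,\alpha^2+k .
\]
Here $(S,\alpha^2+k)$ is a closed connected Riemannian manifold, $\alpha$ is a parallel one-form of unit length, and $k$ restricts to an Einstein metric with constant $-n$ on the leaves of $\ker\alpha$.
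\end{mydef}

A cylindrical manifold satisfies $\Ric=-ng$ and has a Killing field and two ends of infinite volume. Its universal cover splits off a hyperbolic plane. The simplest examples are products of a hyperbolic cylinder with a closed Einstein manifold.

A curve $[0,T)\to M$ is \emph{divergent} if it eventually stays outside each compact subset of $M$. Let $E$ be a union of components of $M\setminus C$, where $C$ is admissible. For $x\in M^\circ$ let $b_E(x)$ be the infimum of the $\hat g$-lengths of the divergent curves in $M^\circ$ which start at $x$ and eventually lie in $E$. As $M^\circ$ is connected, $b_E$ is finite everywhere or nowhere.

\begin{prop}\label{b:prop}
Suppose that $b=b_E$ is finite.
\begin{enumerate}
\item The function $b$ is positive, $1$-Lipschitz for $\hat g$, and invariant under $\psi_\tau$.
\item If $x$ tends to a zero of $X$, then $b(x)\to\infty$.
\item From every $x\in M^\circ$ there issues a unit speed $\hat g$-geodesic $\gamma:[0,T)\to M^\circ$, $T\le b(x)$, which is divergent in $M$, is orthogonal to $X$, and satisfies $b(\gamma(s))=b(x)-s$.
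\end{enumerate}
\end{prop}

\begin{proof}
(1) Only the invariance needs comment. For fixed $\tau$ the set $\bigcup_{|\tau'|\le|\tau|}\psi_{\tau'}(C)$ is compact. So a divergent curve and its image under $\psi_\tau$ end up in the same component of $M\setminus C$.

(2) On the ball of radius $2$ about the zero we have $|\nabla V|\le c$ for some $c>0$. A divergent curve starting at a nearby point $x$ therefore has $\hat g$-length at least $\int_0^1(V(x)+cs)^{-1}ds$, which tends to infinity as $V(x)\to0$.

(3) Every divergent curve from $x$ crosses the $\hat g$-sphere of small radius $\varepsilon$ about $x$. Hence the minimum of $b$ on that sphere is $b(x)-\varepsilon$, and $b$ decreases at unit rate along some geodesic segment from $x$. Extend it to a maximal geodesic $\gamma:[0,T)\to M^\circ$. The same construction can be repeated at any point of $\gamma$. A concatenation of such segments is minimizing by (1), hence unbroken. Thus $b(\gamma(s))=b(x)-s$ on all of $[0,T)$, and $T\le b(x)$. As $s\to T$, the geodesic cannot accumulate in $M^\circ$, by maximality, nor at a zero of $X$, by (2). So it is divergent. Finally, (1) implies that $|(b\circ\gamma)'|$ is at most the $\hat g$-norm of the component of $\gamma'$ orthogonal to $X$. Therefore $\gamma'\perp X$.
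\end{proof}

\subsection{Metrics of cohomogeneity one}

Let $Y=G/K$ be a connected homogeneous space of dimension $n\ge3$, where the Lie group $G$ acts effectively and $K$ is compact. We denote by $G_0$ the identity component of $G$. The $G$-invariant metrics on $Y$ form an open cone $\cM$ in the finite-dimensional vector space $\mathcal S$ of invariant symmetric two-tensors. The space $Y$ is aspherical if and only if its universal cover is diffeomorphic to $\R^n$. We will use the following theorem of B\'erard-Bergery \cite{BB}.

\begin{prop}\label{BB:prop}
If $Y$ is aspherical, then $\scal(\gamma)\le0$ for all $\gamma\in\cM$. If $G$ is connected and $Y$ is not aspherical, then $\scal(\gamma)>0$ for some $\gamma\in\cM$.
\end{prop}

A curve $g_t$ in $\cM$, defined on an interval $I$, determines a $G$-invariant metric
\begin{equation}\label{metric:eq}
g=dt^2+g_t
\end{equation}
on $I\times Y$, which is complete if $I=\R$. We write
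\[
L=\tfrac12 g_t^{-1}g_t',\qquad H=\tr L,\qquad L_0=L-\tfrac Hn\Id,\qquad |L|^2=\tr L^2 ,
\]
and $v$ for the volume density of $g_t$ relative to a fixed invariant metric, so that $v'=Hv$.

\begin{mydef}
A metric \eqref{metric:eq} has \emph{conformal infinity} $h\in\cM$ if $e^{-2t}g_t\to h$ as $t\to+\infty$.
\end{mydef}

The two questions addressed below can now be stated together.

\begin{prob}
How many ends of infinite volume can a complete Einstein manifold with a Killing field have? Which homogeneous metrics are conformal infinities of complete Einstein metrics \eqref{metric:eq}?
\end{prob}

\section{Einstein equation for metrics with symmetry}

Here we collect the local consequences of the Einstein equation. From now on, \emph{Einstein} means $\Ric_g=-ng$, which for negative scalar curvature is only a choice of scale.

\subsection{Killing fields and the optical Riccati equation}

The \emph{twist} of $X$ is the skew-symmetric endomorphism $\Omega$ of $X^\perp$ defined on $M^\circ$ by $\langle\Omega Z,Z'\rangle=V^{-1}\langle\nabla_ZX,Z'\rangle$. The one-form $\alpha=V^{-2}g(X,\cdot)$ is invariant under $X$ and satisfies $\alpha(X)=1$, so $\iota_Xd\alpha=0$. It follows that $\alpha$ is closed if and only if $\Omega=0$. The next statement is a standard form of Bochner's identity, compare \cite{BL}.

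\begin{prop}\label{bochner:prop}
Let $g$ be Einstein. Then
\begin{equation}\label{ell:eq}
\Delta\ell=n+|\Omega|^2 .
\end{equation}
More generally, if $X_1,\dots,X_m$ are commuting and pointwise independent Killing fields with Gram matrix $Q$, then $\Delta\big(\frac1{2m}\log\det Q\big)\ge n$.
\end{prop}

\begin{proof}
We may assume that $Q$ is the identity matrix at the point in question. Bochner's formula reads $\frac12\Delta|X_j|^2=|\nabla X_j|^2+n|X_j|^2$. For commuting Killing fields, $\nabla Q_{ij}=-2\nabla_{X_i}X_j$, and this vector is orthogonal to all the $X_l$. Hence
\[
\tfrac12\Delta\log\det Q=mn+\sum_j\Big(|\nabla X_j|^2-2\sum_i|\nabla_{X_i}X_j|^2\Big).
\]
Since $\nabla X_j$ is skew-symmetric, the term in brackets is the squared norm of its block on $\{X_1,\dots,X_m\}^\perp$.
\end{proof}

\begin{prop}\label{riccati:prop}
Let $g$ be Einstein, and let $u$ be a smooth function on an open subset of $M^\circ$ with $Xu=0$ and $V|\nabla u|=1$. Put $\nu=V\nabla u$ and $\cW=\{\nu,\xi\}^\perp$, and let $A$ be the restriction of $V\nabla^2u$ to $\cW$. Then $V\Delta u=\tr A$ and
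\begin{equation}\label{riccati:eq}
V\,\nu(\Delta u)=-|A|^2-2|\Omega\nu|^2-|\Omega|^2 .
\end{equation}
In particular, along an integral curve of $\nu$, parametrized by $\sigma$ with $d\sigma=V\,ds_g$, where $s_g$ is the $g$-arc length,
\begin{equation}\label{riccati2:eq}
\frac{d}{d\sigma}\Delta u\le-\frac{(\Delta u)^2}{n-1}.
\end{equation}
\end{prop}

\begin{proof}
Let $B=V\nabla^2u$. Differentiating $|\nabla u|=e^{-\ell}$ gives $B(\nu,\cdot)=-d\ell$. Differentiating $\langle\nabla u,X\rangle=0$ gives $B(\xi,Z)=-V^{-1}\langle\nu,\nabla_ZX\rangle$. Since $\nabla_XX=-V\nabla V$, we find, for $W\in\cW$,
\begin{gather*}
B(\nu,\nu)=-\nu(\ell),\qquad B(\xi,\xi)=\nu(\ell),\qquad B(\nu,\xi)=0,\\
B(\nu,W)=-W(\ell),\qquad B(\xi,W)=\langle\Omega\nu,W\rangle .
\end{gather*}
As $\xi(\ell)=0$, this shows that $\tr B=\tr A$ and
\[
|B|^2=2|\nabla\ell|^2+2|\Omega\nu|^2+|A|^2 .
\]
Bochner's formula for $|\nabla u|^2=e^{-2\ell}$, multiplied by $V^2$, is
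\[
2|\nabla\ell|^2-\Delta\ell=|B|^2+V\nu(\Delta u)-n .
\]
Inserting \eqref{ell:eq} yields \eqref{riccati:eq}. For \eqref{riccati2:eq} use $|A|^2\ge(\tr A)^2/(n-1)$ and $\nu=V\,d/d\sigma$.
\end{proof}

Note that the Einstein constant has cancelled in \eqref{riccati:eq}.

\subsection{Einstein equation in cohomogeneity one}

Let $r_t$ be the Ricci endomorphism of $g_t$. The tangential, normal and mixed components of $\Ric_g=-ng$ for the metric \eqref{metric:eq} are (see for example \cite{EW})
\begin{align}
L'+HL&=r_t+n\,\Id,\label{tan:eq}\\
H'+|L|^2&=n,\label{nor:eq}\\
\dv L&=0.\label{mix:eq}
\end{align}
Equation \eqref{tan:eq} is a second order ordinary differential equation on $\cM$. Its trace is
\begin{equation}\label{trace:eq}
H'=n^2-H^2+\scal(g_t).
\end{equation}
Given \eqref{tan:eq}, equation \eqref{nor:eq} is therefore equivalent to the constraint
\begin{equation}\label{con:eq}
|L_0|^2+\tfrac{n-1}{n}\,(n^2-H^2)=-\scal(g_t).
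\end{equation}

\begin{prop}\label{umb:prop}
A solution of \eqref{tan:eq} with $L(0)=\kappa\,\Id$ and $\scal(g_0)=n(n-1)(\kappa^2-1)$ defines an Einstein metric.
\end{prop}

\begin{proof}
By \eqref{tan:eq}, the only components of $\Ric_g+ng$ are its normal component $e(t)$ and its mixed component $J_t$, an invariant one-form on $Y$. Both vanish at $t=0$ by the hypotheses. The contracted Bianchi identity gives $J'+HJ=0$ and $e'+2He+2\dv J=0$, so they vanish identically.
\end{proof}

\begin{prop}\label{bound:prop}
Let $\mathcal K\subset\cM$ be compact and $T_1>0$. There is a compact subset of $T\cM$ which contains $(g_t,g_t')$, $t\in I$, for every Einstein metric \eqref{metric:eq} such that $|I|\le T_1$, $|H|\le n$ on $I$, and $g_t\in\mathcal K$ for some $t\in I$.
\end{prop}

\begin{proof}
Integration of \eqref{nor:eq} gives $\int_I|L|^2\le nT_1+2n$. So $\int_I|L|$ is bounded, and $g_t$ stays in a fixed compact subset of $\cM$. Then \eqref{con:eq} bounds $L_0$.
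\end{proof}

\section{Solutions of cohomogeneity one}\label{sol:sec}

We first solve a boundary value problem on a finite interval, and then send both end points to infinity.

\subsection{Solutions with an umbilic orbit}

Degree theory was applied to a Dirichlet problem in cohomogeneity one, with compact orbits, by Buttsworth \cite{Bu}. We prescribe the metric on one boundary orbit only and require the other to be totally umbilic. The latter condition is familiar from holography \cite{Ta}.

\begin{prop}\label{bvp:prop}
Let $Y$ be aspherical and let $\gamma\in\cM$ satisfy $\scal(\gamma)>-n(n-1)$. For every $T>0$ there is an Einstein metric \eqref{metric:eq} on $[0,T]\times Y$ with
\[
g_T=\gamma,\qquad H(T)>0,\qquad |H|\le n .
\]
\end{prop}

\begin{proof}
For $(\gamma_0,\kappa)\in\cM\times\R$ let $g_t$ be the solution of \eqref{tan:eq} with $g_0=\gamma_0$ and $L(0)=\kappa\,\Id$. Let $\mathcal U\subset\cM\times\R\times[0,\infty)$ be the relatively open set of those $(\gamma_0,\kappa,T)$ for which this solution exists on $[0,T]$ and has $H(T)>0$. Define
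\[
F:\mathcal U\to\mathcal S\times\R,\qquad
F(\gamma_0,\kappa,T)=\big(g_T-\gamma,\ \scal(\gamma_0)-n(n-1)(\kappa^2-1)\big).
\]
By Proposition \ref{umb:prop}, each zero of $F$ gives an Einstein metric.

We claim that $|H|\le n$ on $[0,T]$ for such a metric. By Proposition \ref{BB:prop} all the metrics $g_t$ have $\scal\le0$. Hence $\kappa^2\le1$, and \eqref{trace:eq} gives $H'\le n^2-H^2$. As $H(0)=n\kappa\le n$, it follows that $H\le n$. If $H<-n$ at some time, then this inequality persists up to time $T$, contrary to $H(T)>0$. This proves the claim.

By \eqref{con:eq} we also have the uniform bound
\[
H(T)^2\ge\tfrac n{n-1}\big(\scal(\gamma)+n(n-1)\big)>0 .
\]
Together with Proposition \ref{bound:prop}, this shows that for each $T_1$ the zeros of $F$ with $T\le T_1$ form a compact subset of $\mathcal U$. By excision and homotopy invariance, the Brouwer degree of $F(\cdot,\cdot,T)$ is defined and independent of $T$.

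For $T=0$ the only zero is $(\gamma,\kappa_0)$, where $\kappa_0$ is the positive root of $\scal(\gamma)=n(n-1)(\kappa^2-1)$. The Jacobian matrix at this point is block triangular and invertible. So the degree is $\pm1$, and there is a zero for every $T$.
\end{proof}

\subsection{Solutions with prescribed conformal infinity}

\begin{thm}\label{fill:thm}
Let $Y=G/K$ be as above, $n\ge 3$.
\begin{enumerate}
\item If $Y$ is aspherical, then every $h\in\cM$ is the conformal infinity of a complete $G$-invariant Einstein metric $g=dt^2+g_t$ on $\R\times Y$. With $\rho=e^{-t}$, the metric $\rho^2g$ has a $C^2$ extension to $\rho=0$.
\item Conversely, if $G$ is connected and every $h\in\cM$ is the conformal infinity of such a metric, then $Y$ is aspherical.
\end{enumerate}
\end{thm}

\begin{proof}
(1) For large $s$ we apply Proposition \ref{bvp:prop} with $\gamma=e^{2s}h$ and $T=2s$. After a translation we obtain an Einstein metric on $[-s,s]\times Y$ with $g_s=e^{2s}h$, $H(s)>0$ and $|H|\le n$.

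Let $\mathcal K=\{\gamma\in\cM\mid h/2\le\gamma\le2h\}$, and choose $c>0$ with $|\scal|\le c$ on $\mathcal K$. Choose $t_0\ge0$ with $ce^{-2t_0}<n(n-1)$, and let $[t_1,s]\subset[t_0,s]$ be the largest interval on which $e^{-2t}g_t\in\mathcal K$. On this interval, \eqref{con:eq} gives
\[
|L_0|^2+\tfrac{n-1}n(n^2-H^2)\le ce^{-2t},
\]
and both terms on the left are non-negative. In particular $H$ has no zero, so it is positive. We conclude that
\begin{equation}\label{L:eq}
|L-\Id|\le c_1e^{-t},
\end{equation}
where $c_1$ depends only on $c$ and $n$. Since $(e^{-2t}g_t)'=2e^{-2t}g_t(L-\Id)$, integration from $s$ yields
\begin{equation}\label{g:eq}
\exp(-2c_1e^{-t})\,h\le e^{-2t}g_t\le\exp(2c_1e^{-t})\,h .
\end{equation}
If $t_0$ is so large that $\exp(2c_1e^{-t_0})<2$, this forces $t_1=t_0$. Thus \eqref{L:eq} and \eqref{g:eq} hold on $[t_0,s]$, with $t_0$ and $c_1$ independent of $s$.

By Proposition \ref{bound:prop}, on each fixed compact interval containing $t_0$ the solutions stay in a compact subset of $T\cM$ as $s\to\infty$. A subsequence converges locally uniformly to a solution of \eqref{tan:eq}--\eqref{mix:eq} on $\R$. The corresponding metric is complete, and it has conformal infinity $h$ by \eqref{g:eq}.

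For the regularity, observe that $e^{2t}r_t$ and $e^{-nt}v$ converge as $t\to\infty$, the latter to a positive number. The trace-free part of \eqref{tan:eq} says that $(vL_0)'$ is $v$ times the trace-free part of $r_t$. As $n>2$, it follows that $e^{2t}L_0$ converges. By \eqref{con:eq}, so does $e^{2t}(n-H)$. Hence $P=e^{2t}(L-\Id)$ converges. By \eqref{tan:eq},
\[
P'=2P+e^{2t}r_t-HP+e^{2t}(n-H)\,\Id
\]
converges too. Now $\rho^2g=d\rho^2+\bar g$ with $\bar g=\rho^2g_t$, and
\[
\partial_\rho\bar g=-2\rho\,\bar gP,\qquad
\partial_\rho^2\bar g=-2\bar gP+4\rho^2\bar gP^2+2\bar gP' .
\]
Both expressions extend continuously to $\rho=0$.

(2) Equation \eqref{nor:eq} implies $H'\le n-H^2/n$. A solution of this inequality which is defined on all of $\R$ satisfies $|H|\le n$. So $\scal(g_t)\le0$ by \eqref{con:eq}, and $\scal(h)\le0$ in the limit. The assertion follows from Proposition \ref{BB:prop}.
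\end{proof}

\subsection{The second end}

\begin{prop}\label{cusp:prop}
Suppose that $G_0$ is unimodular and not semisimple. Then the metrics of Theorem \ref{fill:thm} satisfy $\int_{-\infty}^0v\,dt<\infty$.
\end{prop}

\begin{proof}
The Lie algebra $\mathfrak g$ has a non-zero abelian ideal. Let $X_1,\dots,X_m$ be a basis of it, viewed as Killing fields of $g$. These fields are pointwise independent. Indeed, if an element $Z$ of the ideal vanishes at some point, then $\mathrm{ad}\,Z$ is nilpotent and also semisimple, the isotropy groups being compact. So $Z$ is central and vanishes everywhere.

Let $\lambda=\frac1{2m}\log\det Q$ as in Proposition \ref{bochner:prop}. Each element of $G_0$ changes $\lambda$ by an additive constant, so $d\lambda$ is $G_0$-invariant. Hence $p=\partial_t\lambda$ depends only on $t$, and the gradient of $\lambda$ along an orbit is an invariant vector field. By unimodularity that vector field has zero divergence. Proposition \ref{bochner:prop} therefore gives
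\begin{equation}\label{p:eq}
p'+Hp\ge n .
\end{equation}
At any point, $p$ is the mean of the numbers $p_i=\langle Le_i,e_i\rangle$, where $(e_i)$ is an orthonormal basis of the span of the $X_j$. For each $i$ we have $|L|^2\ge p_i^2+(H-p_i)^2/(n-1)$. By convexity the same inequality holds with $p$ in place of $p_i$. For $\theta=H-p$, equations \eqref{nor:eq} and \eqref{p:eq} now imply
\[
\theta'\le Hp-|L|^2\le p\,\theta-\frac{\theta^2}{n-1}.
\]
With $U=\exp\int_0^tp$ and $w=\theta/U$, this becomes $w'\le-Uw^2/(n-1)$. By \eqref{L:eq}, $\theta\to n-1$ as $t\to+\infty$. As $w$ is non-increasing, it is positive everywhere. Integrating $(1/w)'\ge U/(n-1)$, we obtain $\int_{-\infty}^0U<\infty$.

By \eqref{p:eq} we have $(vp)'\ge nv$. If $p(t_1)\le0$ for some $t_1$, then $p<0$ on $(-\infty,t_1)$, and $U\ge U(t_1)$ there. This is impossible. So $p>0$, and $n\int_{-\infty}^0v\le v(0)p(0)$.
\end{proof}

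\begin{cor}
Let $(N,h)$ be a closed, connected, aspherical, locally homogeneous Riemannian manifold of dimension at least three. Then $\R\times N$ carries a complete Einstein metric with one end conformally compact, of conformal infinity $[h]$. If the isometry group of the universal cover of $N$ is not semisimple, then the other end has finite volume.
\end{cor}

\begin{proof}
The universal cover $Y$ is homogeneous \cite{Si}. Let $G$ be its full isometry group. It contains $\pi_1(N)$ as a cocompact lattice and is therefore unimodular. The metric of Theorem \ref{fill:thm} descends to $\R\times N$, and Proposition \ref{cusp:prop} applies.
\end{proof}

\begin{rem}
For the three-dimensional Heisenberg group, with $G$ its full isometry group, the classification in \cite{CS} identifies our solution with the one-loop deformed universal hypermultiplet. In general we make no claim of uniqueness.
\end{rem}

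\subsection{A solution with non-aspherical orbits}

The second part of Theorem \ref{fill:thm} leaves room for individual complete solutions with non-aspherical orbits, and these do exist. The group below is similar to those on which Will \cite{Wi} found left-invariant metrics of negative Ricci curvature.

\begin{prop}\label{ex:prop}
There is a complete Einstein metric \eqref{metric:eq} on $\R\times Y$, where $Y=S^2\times\R^{13}$ and $G=(\mathrm{SO}(3)\times\R)\ltimes\R^{12}$.
\end{prop}

\begin{proof}
Here $n=15$. Write the points of $Y$ as $(e,s,w)\in S^2\times\R\times(\R^3)^4$, and let $(R,s_0,w_0)\in G$ act by $(e,s,w)\mapsto(Re,\,s+s_0,\,e^{-s_0}Rw+w_0)$. Let $\Pi$ be the orthogonal projection of $\R^3$ onto $\R e$, and $\Pi^\perp=\Id-\Pi$. Consider the invariant metrics
\[
g_t=a^2ds^2+f^2g_{S^2}+a^2e^{2s}\sum_{j=1}^4\langle\Phi\,dw_j,dw_j\rangle,\qquad
\Phi=e^{4\delta/3}\,\Pi+e^{-2\delta/3}\,\Pi^\perp,
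\]
where $a$, $f$, $\delta$ are functions of $t$.

For a metric $g_B+Q_{IJ}\,dw^Idw^J$, with $Q$ a matrix function on $B$ and $\phi=\frac12\log\det Q$, the mixed Ricci curvature vanishes. The Ricci tensor along $B$ and the Ricci endomorphism along the fibre are
\[
\Ric_B-\nabla^2\phi-\tfrac14\tr(Q^{-1}dQ\otimes Q^{-1}dQ)
\qquad\text{and}\qquad
-\tfrac12e^{-\phi}\dv_B(e^{\phi}Q^{-1}\nabla Q).
\]
In our case $B=S^2\times\R$ and $\phi=12s+\mathrm{const}$. For a unit vector $y\in T_eS^2$ we have $\Phi^{-1}\partial_y\Phi=(e^{2\delta}-1)(ye^\top+e^{-2\delta}ey^\top)$, where $e^{\pm2\delta}$ denotes the exponential. Hence
\[
\tfrac14\tr(\Phi^{-1}\partial_y\Phi)^2=2\sinh^2\delta,\qquad
\dv_{S^2}(\Phi^{-1}\nabla\Phi)=2\sinh(2\delta)\,(\Pi^\perp-2\Pi).
\]
Put
\[
z=\frac{4\cosh2\delta-5}{f^2},\qquad \eta(\delta)=\frac{\sinh2\delta}{4\cosh2\delta-5}.
\]
Then $r_t$ equals $-12/a^2$ on $\partial_s$, equals $-z$ on $TS^2$, and equals $-12/a^2+\eta z\,(2\Pi-\Pi^\perp)$ on each copy of $\R^3$. With $p=a'/a$, $q=f'/f$ and $v=a^{13}f^2$, equation \eqref{tan:eq} reduces to
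\[
(vp)'=v\,(15-12a^{-2}),\qquad (vq)'=v\,(15-z),\qquad (v\delta')'=3v\eta z .
\]
At $t=0$ we take $p=q=\delta'=0$, $\delta=2$, $z=8$ and $12a^{-2}=15-\frac1{13}$. Then
\[
\scal(g_0)=-156a^{-2}-2z=-210=-n(n-1),
\]
so the solution is Einstein by Proposition \ref{umb:prop}. It is even in $t$.

For $t>0$, the first equation shows that $p>0$ and the third that $\delta'>0$. The function $\eta$ is decreasing for $\delta\ge2$, and $\eta_0=\eta(2)<0.27$, so that $192\eta_0^2<14$. Moreover,
\[
(\log z)'=8\eta\,\delta'-2q .
\]
Thus $(\log z)''(0)=192\eta_0^2-14<0$, and $z$ decreases initially. As long as $z\le8$, we have $(vq)'\ge7v$ and $(v\delta')'\le24\eta_0v$. Hence $q>0$, $\delta'\le\frac{24}7\eta_0q$, and
\[
(\log z)'\le\big(\tfrac{192}7\eta_0^2-2\big)q<0 .
\]
So $z\le8$ and $H=13p+2q>0$ for as long as the solution exists.

Now \eqref{nor:eq} gives $\int_0^t|L|^2\le nt$. On bounded intervals $g_t$ therefore stays in a compact subset of $\cM$, and $L$ stays bounded because $(vL)'=v(r_t+n\,\Id)$. The solution extends to all of $\R$.
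\end{proof}

\section{Ends of complete solutions}\label{ends:sec}

We return to arbitrary cohomogeneity. In this section $(M,g)$ is a complete Einstein manifold and $X\not\equiv0$ is a Killing field. We keep the notation of Section \ref{optical:sec}.

\subsection{Optical distance to an end}

Let $\varphi_t$ be the local flow of $\nabla\ell$ on $M^\circ$. By \eqref{ell:eq}, the Jacobian of $\varphi_t$ is at least $e^{nt}$ for $t\ge0$.

\begin{prop}\label{escape:prop}
For almost every $x\in M^\circ$, the maximal forward trajectory $t\mapsto\varphi_t(x)$ is divergent in $M$ and has finite $\hat g$-length. If $C$ is admissible and $E$ is a component of $M\setminus C$ of infinite volume, then $b_E$ is finite.
\end{prop}

\begin{proof}
Let the trajectory be defined on $[0,T)$. Along it we have $\ell'=|\nabla\ell|^2$. By the Cauchy--Schwarz inequality, its $\hat g$-length is
\begin{equation}\label{length:eq}
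\int_0^Te^{-\ell}|\nabla\ell|\,dt\le e^{-\ell(x)/2}\Big(\int_0^Te^{-\ell}dt\Big)^{1/2}.
\end{equation}
If $T<\infty$, this is finite. In that case the trajectory eventually leaves every compact subset of $M^\circ$. Since $V\ge V(x)$ along it, it is divergent in $M$.

For $T=\infty$ we fix $o\in M$. For $j\in\mathbb N$, let $A_j$ be the set of those $x$ for which $\varphi_j(x)$ is defined and lies in the ball $B(o,j/2)$. Bishop's inequality gives $\vol B(o,r)\le c\,e^{nr}$, and so
\[
\vol A_j\le e^{-nj}\vol B(o,j/2)\le c\,e^{-nj/2}.
\]
By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many $A_j$. If $T=\infty$ for such an $x$, then for large $j$
\[
\ell(\varphi_j(x))-\ell(x)=\int_0^j|\nabla\ell|^2dt\ \ge\ \frac{d(x,\varphi_j(x))^2}{j}\ \ge\ \frac j5 .
\]
So the non-decreasing function $\ell(\varphi_t(x))$ grows at least linearly. Hence the trajectory is divergent and \eqref{length:eq} is finite.

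It remains to bound the volume of the set of points whose forward trajectory meets $\partial C$. This set is the image of the map $(y,t)\mapsto\varphi_{-t}(y)$, defined on a relatively open subset of $(\partial C\cap M^\circ)\times[0,\infty)$. The Jacobian of that map is at most $|\nabla\ell|(y)\,e^{-nt}$. By the area formula and \eqref{adm:eq}, the set has finite volume. So if $E$ has infinite volume, the trajectories from a subset of positive measure stay in $E$. Almost all of them are divergent and of finite $\hat g$-length.
\end{proof}

Recall that a continuous function $b$ is superharmonic \emph{in the barrier sense} if, for every point $x$ and every $\varepsilon>0$, there is a smooth function $\beta\ge b$ near $x$ with $\beta(x)=b(x)$ and $\Delta\beta(x)\le\varepsilon$. Such functions satisfy the strong minimum principle and the comparison principle with harmonic functions \cite{Ca,EH}.

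\begin{prop}\label{super:prop}
If $b=b_E$ is finite, then it is superharmonic on $M^\circ$ in the barrier sense.
\end{prop}

\begin{proof}
Let $x\in M^\circ$, let $\gamma:[0,T)\to M^\circ$ be given by Proposition \ref{b:prop}, and fix $0<s<s'<T$. The arc $\gamma([0,s'])$ is embedded and orthogonal to $X$. So it lies in an embedded hypersurface $\Sigma\subset M^\circ$ transverse to $X$. Give $\Sigma$ the quotient metric $\hat g_\Sigma$, in which the norm of a vector is the $\hat g$-norm of its component orthogonal to $X$. The map $(y,\tau)\mapsto\psi_\tau(y)$ is a local diffeomorphism $\Sigma\times\R\to M^\circ$. For the pull-back of $\hat g$, the projection onto $(\Sigma,\hat g_\Sigma)$ is a Riemannian submersion.

Curves in $\Sigma$ have horizontal lifts, and $b$ is invariant, so $b$ is $1$-Lipschitz on $(\Sigma,\hat g_\Sigma)$. Consequently $\gamma|_{[0,s']}$ is a minimizing geodesic of $\Sigma$, and $\gamma(s)$ has no conjugate point on $\gamma([0,s))$. The exponential map of $\Sigma$ at $\gamma(s)$ thus defines a smooth local distance function $u$ from $\gamma(s)$ near $\gamma([0,s))$. We extend it to an $X$-invariant function on a neighbourhood of this arc in $M^\circ$. Then $V|\nabla u|=1$, the reversed curve $\gamma$ is an integral curve of $\nabla u$ up to parametrization, and
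\[
b\le b(\gamma(s))+u\quad\text{near }x,\quad\text{with equality at }x .
\]

Measure the parameter $\sigma$ of Proposition \ref{riccati:prop} from $\gamma(s)$. Its value at $x$ is $\sigma_s=\int_0^sV(\gamma(\tau))^2d\tau$. Inequality \eqref{riccati2:eq} holds on $(0,\sigma_s]$. If $\Delta u(x)>0$, then $\Delta u$ is positive on this whole interval and $\frac d{d\sigma}(1/\Delta u)\ge1/(n-1)$. In any case
\[
\Delta u(x)\le\frac{n-1}{\sigma_s}.
\]
The $g$-length of $\gamma|_{[0,s]}$ is $\int_0^sV(\gamma(\tau))\,d\tau\le(T\sigma_s)^{1/2}$. It tends to infinity as $s\to T$, because $\gamma$ is divergent and $g$ is complete. Since $T<\infty$, we conclude that $\sigma_s\to\infty$.
\end{proof}

\begin{cor}\label{vol:cor}
The volume of $M$ is infinite.
\end{cor}

\begin{proof}
Take any admissible $C$ and $E=M\setminus C$. Then $b=b_E$ is finite by the first part of Proposition \ref{escape:prop}. By Propositions \ref{b:prop} and \ref{super:prop}, the function $\min(b,1+\inf b)$ extends to a bounded, non-constant superharmonic function on $M$. No such function exists on a complete manifold of finite volume \cite{CY}.
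\end{proof}

\subsection{The number of ends}

\begin{thm}\label{main:thm}
Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n+1\ge3$ with $\Ric_g=-ng$, which admits a Killing field $X\not\equiv0$. Then either $M$ has exactly one end of infinite volume, or $(M,g)$ is cylindrical.
\end{thm}

\begin{proof}
In view of Corollary \ref{vol:cor}, we may assume that there is an admissible domain $C$ such that $M\setminus C$ has at least two components of infinite volume. Let $E_+$ be one of them, and let $E_-$ be the union of all the other components. By Proposition \ref{escape:prop}, both functions $b_\pm=b_{E_\pm}$ are finite.

\emph{The sum $b_++b_-$ is constant.} Take two divergent curves from a point $x\in M^\circ$, ending in $E_+$ and in $E_-$. Their union meets $C$ at some point $y$, and $b_+(y)+b_-(y)$ is at most the sum of their $\hat g$-lengths. So the infimum $D$ of $b_++b_-$ over $M^\circ$ equals its infimum over $C\cap M^\circ$. By Proposition \ref{b:prop}(2), it is attained. Proposition \ref{super:prop} and the strong minimum principle give
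\[
b_++b_-\equiv D .
\]
In particular $b_\pm$ are bounded, so $X$ has no zeros. The function $u=b_+:M\to(0,D)$ is both subharmonic and superharmonic, hence smooth and harmonic. By Proposition \ref{b:prop} it satisfies $Xu=0$ and $V|\nabla u|=1$. Equation \eqref{riccati:eq} now shows that
\begin{equation}\label{rigid:eq}
A=0,\qquad\Omega=0 .
\end{equation}

\emph{The level sets of $u$ are compact.} The vector field $N=V^2\nabla u$ has unit $\hat g$-length and satisfies $Nu=1$. A maximal integral curve of $-N$ has finite $\hat g$-length, so it is divergent. It cannot end in $E_-$, since $b_-=D-u$ increases along it. Hence it ends in $E_+$, and $u\to0$ along it. In the same way $u\to D$ along the maximal integral curves of $N$. The flow of $N$ therefore identifies $M$ with $(0,D)\times S$, where $S=u^{-1}(D/2)$ is connected.

If $S$ were not compact, the complement of $[\varepsilon,D-\varepsilon]\times S'$ would be connected for every $\varepsilon>0$ and every compact $S'\subset S$. These compact sets exhaust $M$, so $M\setminus C$ would have only one unbounded component. Thus $S$ is compact.

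\emph{The metric is cylindrical.} Write
\[
g=V^2(du^2+\alpha^2)+k,\qquad\alpha=V^{-2}g(X,\cdot).
\]
The fields $N$ and $X$ commute and span the kernel of $k$. By \eqref{rigid:eq}, $\alpha$ is closed, and so $\mathcal L_N\alpha=0$. On $\cW$ we have $\mathcal L_Nk=\mathcal L_Ng=2VA=0$, whence $\mathcal L_Nk=0$. Therefore $\alpha$ and $k$ are pulled back from $S$, and both are invariant under $X$. In suitable local coordinates $(u,\phi,y)$,
\[
X=\partial_\phi,\qquad g=e^{2\ell(u,y)}(du^2+d\phi^2)+k_{ij}(y)\,dy^idy^j .
\]
For a metric of this form, $\Ric(\partial_u,\partial_{y^i})=-\partial_u\partial_{y^i}\ell$. This vanishes, and $S$ is connected, so $\ell=\ell_1(u)+\ell_2$ with $\ell_2\in C^\infty(S)$. Equation \eqref{ell:eq} becomes
\[
c\,e^{-2\ell_2}+\Delta_k\ell_2+2|d\ell_2|_k^2=n,\qquad c=e^{-2\ell_1}\ell_1'' ,
\]
which shows that $c$ is constant. Evaluating at a maximum and at a minimum of $\ell_2$, we get
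\[
c\,e^{-2\max\ell_2}\ \ge\ n\ \ge\ c\,e^{-2\min\ell_2}.
\]
Hence $c>0$ and $\ell_2$ is constant. So $V$ depends only on $u$, and $\ell''=ne^{2\ell}$.

The arc length $t$, defined by $dt=V\,du$, ranges over $\R$ by completeness, and $d^2V/dt^2=nV$. As $V>0$ and $\int_\R dt/V=D<\infty$, we have $V=\cosh(\sqrt n\,t)$ after translating $t$ and rescaling $X$. Locally, $g$ is then the product of $k$ with a surface of curvature $-n$. So $k$ is Einstein with constant $-n$, the form $\alpha$ is parallel for $\alpha^2+k$, and $(M,g)$ is cylindrical.
\end{proof}

\begin{cor}\label{pi1:cor}
In the situation of Theorem \ref{main:thm}, suppose that the universal cover of $M$ does not split off a hyperbolic plane. Let $C\subset M$ be compact and let $E$ be the component of $M\setminus C$ of infinite volume. Then $\pi_1(E)\to\pi_1(M)$ is surjective.
\end{cor}

\begin{proof}
Enlarging $C$, we may assume that it is admissible. Let $\hat M\to M$ be the Riemannian covering associated with the image of $\pi_1(E)$. The closure of $E$ lifts isometrically to a closed domain $\hat E\subset\hat M$ with compact boundary. If the covering is non-trivial, then the preimage of $E$ has a further component, which lies outside $\hat E$ and has infinite volume. So $\hat M\setminus\partial\hat E$ has at least two components of infinite volume. Since $X$ lifts to $\hat M$, Theorem \ref{main:thm} shows that $\hat M$ is cylindrical. This contradicts the hypothesis.
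\end{proof}

\begin{cor}\label{PE:cor}
Let $(M,g)$ be a complete Einstein manifold of dimension at least three with non-discrete isometry group. Suppose that it has a conformally compact end, with boundary $N$ at infinity. Then all its other ends have finite volume, and $\pi_1(N)\to\pi_1(M)$ is surjective. In particular, a Poincar\'e--Einstein manifold with disconnected conformal infinity has no non-zero Killing field.
\end{cor}

\begin{proof}
The sectional curvature tends to $-1$ along a conformally compact end, so $M$ is not locally a product. Apply Theorem \ref{main:thm} and Corollary \ref{pi1:cor}.
\end{proof}

\begin{cor}\label{QK:cor}
A complete quaternionic K\"ahler manifold of negative scalar curvature with non-discrete isometry group has exactly one end of infinite volume, and this end carries its fundamental group.
\end{cor}

\begin{proof}
In dimension at least eight such a manifold is Einstein and locally irreducible \cite[Chapter 14]{Be}. In dimension four it is Einstein and half conformally flat by definition, whereas a product of two hyperbolic planes is not half conformally flat. So Theorem \ref{main:thm} and Corollary \ref{pi1:cor} apply without exception.
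\end{proof}

\begin{rem}
The metrics \eqref{wormhole:eq} show that the Killing field cannot be dispensed with. The compact-orbit quotients in Proposition \ref{cusp:prop}, among them those of the one-loop deformed universal hypermultiplet, show that further ends of finite volume do occur.
\end{rem}

\end{document}
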